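\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{te}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{note}{Note}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\renewcommand{\phi}{\varphi}

\begin{document}\sloppy

\begin{center}
{\Large\bf Generic holomorphic foliations on Stein manifolds: density and conformal type of leaves.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

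\begin{abstract}
We determine the conformal type of all leaves of a generic $1$-dimensional singular holomorphic foliation on a connected Stein manifold of dimension at least $2$. The separatrices are punctured discs. A countably infinite set of other leaves are annuli, whose moduli are finite and dense in $(0,\infty)$. All remaining leaves are discs. We also prove that every leaf is dense, that the foliation is ergodic, and that its holonomy maps approximate every germ of a biholomorphism between transversal sections.
\end{abstract}

\section{Introduction}

Let $f_1,\dots,f_n$ be entire functions of $n\ge2$ variables. Away from its equilibria, the system
\begin{equation}\label{eq:system}
\dot x_j=f_j(x_1,\dots,x_n),\qquad j=1,\dots,n,
\end{equation}
with complex time splits $\C^n$ into Riemann surfaces, the leaves of a holomorphic foliation. One would like to know their topology, their conformal type and their position in the phase space. For individual systems the answers vary widely. A constant field has leaves isomorphic to $\C$, while polynomial Hamiltonian fields have closed leaves of arbitrarily large genus. For generic foliations, Firsova \cite{F} answered the first question on every Stein manifold. In this paper we answer the other two.

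Throughout, $X$ is a connected Stein manifold of dimension $n\ge2$. A foliation is a $1$-dimensional singular holomorphic foliation of $X$ whose singular locus has codimension at least $2$. As in \cite{F}, a property is \emph{generic} if it holds on a countable intersection of open dense sets for the topology of uniform convergence on nonsingular compact sets (Appendix \ref{app:top}). The modulus of the annulus $\{1<|\zeta|<R\}$ is $\frac1{2\pi}\log R$.

\begin{te}\label{main1}
A generic foliation of $X$ has the following properties.
\begin{enumerate}
\item Every leaf is dense in $X$.
\item Every leaf is biholomorphic to the unit disc, to the punctured unit disc, or to an annulus of finite modulus. All but countably many leaves are discs.
\item The punctured discs are exactly the separatrices, and there are infinitely many of them.
\item There are infinitely many annuli, and their moduli are dense in $(0,\infty)$.
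\end{enumerate}
\end{te}

The method also gives the closure of the holonomy pseudogroup, which turns out to be as large as possible.

\begin{te}\label{main2}
For a generic foliation of $X$ the following holds. Let $T,T'$ be transversal sections at regular points $p,p'$, and let $\phi:(T,p)\to(T',p')$ be any germ of a biholomorphism. Then on some neighborhood of $p$ in $T$ the map $\phi$ is a uniform limit of holonomy maps.
\end{te}

\begin{corollary}\label{main3}
A generic foliation of $X$ is ergodic: a Lebesgue measurable union of leaves has zero or full measure. Moreover, for every regular point $p$ and every $\Lambda\in GL_{n-1}(\C)$ there are complex cycles that pass arbitrarily close to $p$ and have linear holonomy arbitrarily close to $\Lambda$.
\end{corollary}

Theorem \ref{main1} strengthens the first part of the following result, obtained in \cite{TF} for $\C^2$ and in \cite{F} in general.

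\begin{te}[Firsova]\label{firsova}
For a generic foliation of $X$:
\begin{enumerate}
\item at most countably many leaves are homeomorphic to a cylinder, and all other leaves are contractible;
\item all singular points are complex hyperbolic, and all complex cycles are hyperbolic.
\end{enumerate}
\end{te}

We use Theorem \ref{firsova} only in the last step of the proof of Theorem \ref{main1}. Firsova conjectured in \cite{F} that a generic foliation of a Stein manifold has infinitely many cylinders, and that all its leaves are hyperbolic Riemann surfaces. Theorem \ref{main1} confirms both conjectures.

For $X=\C^2$, infinitely many cylinders were found by Golenishcheva-Kutuzova \cite{GK}; see also \cite{GoK}. Density of leaves and ergodicity on $\C^2$ are due to Golenishcheva-Kutuzova and Kleptsyn \cite{GKK}. As far as we know, these facts were not established on other Stein manifolds, and the conformal type of the leaves was not known even on $\C^2$.

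For generic polynomial foliations of fixed degree, hyperbolicity of the leaves was proved by Candel and G\'omez-Mont \cite{CGM}, Glutsyuk \cite{G94} and Lins Neto \cite{LN94}. Loray and Rebelo \cite{LR} constructed open sets of minimal ergodic foliations of $\C P^n$ by finding flows in the closure of the holonomy. Belliart \cite{Bel} showed that suitable pseudogroups near a point of $\C^n$ approximate all germs. Theorem \ref{main2} is a global counterpart of these last two results.

Anosov's conjecture, the analogue of the first part of Theorem \ref{firsova} for polynomial foliations of fixed degree, is not proved here: our perturbations raise the degree. It is known to hold near the Jouanolou foliations \cite{AD,Geh}. See \cite{DS} for this and related problems.

\subsection{Outline of the article.}

In Section \ref{sec:pert} we perturb a foliation by a small meromorphic term whose poles avoid a given compact set. By the classical first order formula of Poincar\'e and Pontryagin, one turn around a pole moves the leaves slightly in the direction of the residue. Many turns therefore produce the flow of the residue, and the residue is at our disposal.

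In Section \ref{sec:hol} we choose the poles so that they catch all the leaves through a compact set at once. This allows us to send all these leaves to a prescribed open set. We then realize prescribed flows on a fixed transversal section.

Section \ref{sec:conf} deals with the conformal type. Two holonomy maps that send a transversal ball into itself with disjoint images force each leaf through the ball to contain a thickened binary tree. The standard energy estimate behind the transience of this tree (see \cite{LP}) shows that the end containing it is not a puncture. The same estimate, applied to many trees, determines the modulus of an annular leaf up to a small error.

In Section \ref{sec:sim} we intersect the resulting open dense sets and prove the main theorems. The Appendix collects the definitions and the standard facts (S1)--(S4), (H1)--(H3) used in the text.

\section{Perturbations supported far away.}\label{sec:pert}

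In this section $\F$ is a foliation with singular locus $\Sigma$. It is given by a section $v$ of $TX\otimes B$ that vanishes exactly on $\Sigma$, where $B$ is a line bundle. We fix a nonempty holomorphically convex compact set $K$. A ball of radius $r$ centered at the origin is denoted by $\B_r$.

\subsection{Admissible functions.}

\begin{df}
A function $g\in\mathcal O(X)$ is \emph{admissible} if it has a holomorphic logarithm in a neighborhood of $K$. For such $g$ we put
$$
\delta_g=\min_K|g|,\qquad \Omega_g=\{x\in X:\ |g(x)|<\delta_g,\ dg(v)(x)\ne0\}.
$$
\end{df}

A product of admissible functions is admissible. So is $c-f$ if $|f|<|c|$ on $K$, and so is $g-c$ if $g$ is admissible and $|c|<\delta_g$. By (S3), any point outside $K$ is a zero of an admissible function.

The open set $\Omega_g$ misses $K\cup\Sigma$. If a leaf meets $K$, then $g$ does not vanish identically on it. Hence every zero of $g$ on this leaf is a limit, in the leaf, of points of $\Omega_g$.

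Near a point of $\Omega_g$ there are coordinates $(t,z)\in\C\times\C^{n-1}$ in which $t=g$ and the leaves are $\{z=\mathrm{const}\}$. A \emph{$g$-box} is a set $\Delta\times W\Subset\Omega_g$, where $\Delta$ is a disc, $W$ is a ball, and such coordinates are defined near its closure. If a vector field has the form $a\,\p_t+Y\p_z$ in a $g$-box, we call $Y(t,z)$ its \emph{transversal component}.

\begin{lemma}\label{link}
Any two points of $X\setminus K$ belong to one connected component of the zero set of some admissible function.
\end{lemma}

\begin{proof}
The stated relation is an equivalence relation on $X\setminus K$, because admissible functions can be multiplied. The set $X\setminus K$ is connected by (S4), so it suffices to show that the classes are open.

Let $q\notin K$. Perturbing the function given by (S3), we find $f_1,f_2\in\mathcal O(X)$ such that $f_j(q)=1$, $|f_j|<1/2$ on $K$, and $df_1(q),df_2(q)$ are independent. For $q'$ close to $q$ the function $(1-f_1)(f_2(q')-f_2)$ is admissible. In local coordinates that include $f_1$ and $f_2$, its zero set contains two intersecting pieces of hyperplanes, one through $q$ and one through $q'$.
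\end{proof}

\subsection{Insertion of flows into the holonomy.}

Take an admissible function $g$, distinct numbers $c_1,\dots,c_N$ with $|c_j|<\delta_g$, and holomorphic vector fields $w_1,\dots,w_N$ on $X$. For $\eps>0$ put
\begin{equation}\label{eq:pert}
v_\eps=v+\frac{\eps}{2\pi i}\,dg(v)\sum_{j=1}^N\frac{w_j}{g-c_j},\qquad H=\bigcup_{j=1}^N\{g=c_j\}.
\end{equation}
This is a meromorphic section of $TX\otimes B$, and it defines a foliation $\F_\eps$ of $X$. All leafwise paths for $\F_\eps$ considered below lie in the set where $v_\eps$ is holomorphic and nonzero, and they avoid $H$.

As $\eps\to0$, the foliation $\F_\eps$ tends to $\F$ uniformly on compact subsets of $X\setminus(H\cup\Sigma)$. Also $H\cap K=\emptyset$. Therefore, to show that $\F$ lies in the closure of a set $\U$, it is enough to construct, for each large $K$, a family \eqref{eq:pert} with $\F_\eps\in\U$ for all small $\eps$.

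\begin{lemma}\label{flow}
Let $\Delta\times W$ be a $g$-box with $c_j\in\Delta$. Let $Y_j$ be the transversal component of $w_j$, and let $\Phi^\theta$, $\theta\in\R$, be the local flow of $Y_j(c_j,\cdot)$ in $W$. Take a loop $\ell$ in $\Delta\setminus\{c_1,\dots,c_N\}$ that has winding number $1$ about $c_j$ and $0$ about the other $c_k$.

Fix $\theta$ and a compact set $A\subset W$ on which $\Phi^\theta$ is defined. Then for small $\eps$ the loop $\ell^{\lfloor\theta/\eps\rfloor}$ lifts to the leaves of $\F_\eps$ in the box, starting from any point of $A$. The resulting holonomy map tends to $\Phi^\theta$ uniformly on $A$.
\end{lemma}

\begin{proof}
In the box $v=dg(v)\,\p_t$. Hence, over $\ell$, the leaves of $\F_\eps$ solve
$$
\frac{dz}{dt}=\frac{\eps}{2\pi i}\sum_k\frac{Y_k(t,z)}{t-c_k}+O(\eps^2),
$$
uniformly for $z$ in compact subsets of $W$. During one turn $z$ changes by $O(\eps)$, so freezing $z$ on the right costs $O(\eps^2)$. By the residue theorem the holonomy along $\ell$ is
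$$
z\mapsto z+\eps\,Y_j(c_j,z)+O(\eps^2).
$$
Up to $O(\eps^2)$ this is one step of Euler's scheme for $\Phi$, and the lemma follows from the convergence of the scheme. For $\theta<0$ use the reversed loop.
\end{proof}

\subsection{Insertion of a polynomial model.}

Fix a countable atlas of $X$. An embedding of a ball of $\C^n$ into $X$ is \emph{rational} if, in one of the charts, it is affine with coefficients in $\mathbb Q+i\mathbb Q$.

\begin{lemma}\label{model}
Let $\xi$ be a polynomial vector field on $\C^n$ and let $R>0$. There are a rational embedding $\iota:\B_R\to X\setminus K$ and a sequence of foliations that tends to $\F$ on compact subsets of $K\setminus\Sigma$, and to the foliation of $\iota_*\xi$ on compact subsets of $\iota(\B_R\setminus\{\xi=0\})$.
\end{lemma}

\begin{proof}
Take $q\notin K$. By (S2) and (S3), the set $K\cup\{q\}$ has a holomorphically convex compact neighborhood $K'\sqcup Q$, where $K\subset K'$, the set $Q$ lies in a chart, and $B$ is trivial near $Q$. Choose $\iota$ with image in $Q$. Approximate the section equal to $v$ near $K'$ and to $\iota_*\xi$ near $Q$ by global sections with isolated zeros.
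\end{proof}

\begin{note}\label{sections}
Both perturbations can be made small as sections of the fixed bundle $TX\otimes B$. For Lemma \ref{model} this is clear. For \eqref{eq:pert}, the product $\Pi=\prod(g-c_j)$ has a logarithm near $K$. By (S2) there is $\psi\in\mathcal O(X)$ with $e^{-\psi}\Pi$ as close to $1$ on $K$ as we wish. For small $\eps$ the holomorphic section $e^{-\psi}\Pi\,v_\eps$ is then close to $v$ on $K$.

The properties of $\F_\eps$ that we establish persist under a small change of the line field on a compact set where this section does not vanish. So they are shared by all nearby sections with isolated zeros. Consequently Theorem \ref{main2}, Corollary \ref{main3} and the hyperbolicity of all leaves also hold for a generic element of the Fr\'echet space of sections of $TX\otimes B$. In particular they hold for a generic system \eqref{eq:system} in the compact-open topology.
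\end{note}

\section{Control of the holonomy.}\label{sec:hol}

\subsection{Sending a compact family of leaves to an open set.}

Let $P\subset X$ be compact, and let $U\subset X$ be open and nonempty. Denote by $\V(P)$ the open set of foliations that are regular on $P$. Let $\U(P,U)\subset\V(P)$ consist of the foliations for which every leaf through $P$ meets $U$.

\begin{pr}\label{minimal}
The set $\U(P,U)$ is open and dense in $\V(P)$.
\end{pr}

\begin{proof}
Openness follows from (H1) and the compactness of $P$. Let $\F\in\V(P)$. Add to $P$ a regular point $p_0\in U$, and take any holomorphically convex $K\supset P$.

\emph{Step 1: the function $g$.} The leaf through a point $p\in P$ contains a point $q_p\notin K$, by Lemma \ref{unbounded}. Choose an admissible $g_p$ with $g_p(q_p)=0$, and let $Z_p$ be the component of $\{g_p=0\}$ that contains $q_p$. The zero $q_p$ is isolated on the leaf. By Hurwitz's theorem, all leaves that pass near $p$ meet $Z_p$.

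By compactness, finitely many sets $Z_{p_1},\dots,Z_{p_m}$ together meet every leaf through $P$. Let $g$ be the product of $g_{p_1},\dots,g_{p_m}$ and of admissible functions that link $q_{p_1}$ with $q_{p_2},\dots,q_{p_m}$ as in Lemma \ref{link}. Then one component $Z$ of $\{g=0\}$ meets every leaf through $P$.

Take the component of $\{|g|<\delta_g\}$ that contains $Z$, and remove from it the proper analytic set $\{dg(v)=0\}$. What is left is a connected open subset of $\Omega_g$ that meets every leaf through $P$. Using the compactness of $P$ again, we find in it a compact connected set $C$ that meets every leaf through $P$.

\emph{Step 2: the poles.} Cover $C$ by finitely many $g$-boxes $\Delta_k\times W_k$, each of which meets $C$. Their union $Q$ is connected. For each $k$ fix $t_k\in\Delta_k$. By (S1) there are finitely many global vector fields whose transversal components span $\C^{n-1}$ over $\R$ at every point of $\{t_k\}\times\overline W_k$.

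Give each of these fields $w_j$ its own number $c_j\in\Delta_k$. Take these numbers so close to $t_k$ that the fields $Y_j(c_j,\cdot)$ still span at every point of $W_k$. We may assume that all the numbers $c_j$, for all boxes, are distinct. The group of local transformations generated by the real flows of these fields has open orbits in $W_k$, so it is transitive on $W_k$. Let $\F_\eps$ be the family \eqref{eq:pert} with all these poles.

\emph{Step 3: moving the leaves.} Let $x,y\notin H\cup\Sigma$. Write $x\rightsquigarrow y$ if for every neighborhood $V$ of $y$ there is a neighborhood $V'$ of $x$ such that, for all small $\eps$, each point of $V'$ is joined to $V$ by a path in a leaf of $\F_\eps$. This relation is transitive. By (H1) and (H2), it holds when $x$ and $y$ lie on one leaf of $\F$.

By Lemma \ref{flow} and Step 2, it therefore holds for any two points of $(\Delta_k\times W_k)\setminus H$. Since $Q$ is connected and $H$ is nowhere dense, it holds for any two points of $Q\setminus H$.

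Every leaf through $P$ meets $Q$ and is not contained in $H$, so it meets $Q\setminus H$. Thus $p\rightsquigarrow p_0$ for all $p\in P$. By the compactness of $P$, we get $\F_\eps\in\U(P,U)$ for all small $\eps$.
\end{proof}

\subsection{Prescribed flows on a fixed transversal section.}

Let $T$ be a holomorphically embedded ball $\B_4\subset\C^{n-1}$ in $X$. Denote by $\V(T)$ the open set of foliations that are transversal to $T$ on $\overline\B_3$ and have a holonomy map $\chi:\overline\B_3\to T$ with $|\chi(z)-z/4|<\eta$. Here $\eta=\eta(n)$ is a small constant. By Cauchy's estimates we can choose it so that $\chi$ maps $\B_2$ biholomorphically onto a convex subset of $\B_1$, and is a strict contraction of $\overline\B_1$.

Let $Y$ be a polynomial vector field on $\C^{n-1}$ with flow $\Phi_Y$, and let $k\ge2$. Denote by $A(Y,k)$ the compact set of points whose trajectories stay in $\overline\B_{1-1/k}$ for $0\le\theta\le1$. Let $\U(T,Y,k)\subset\V(T)$ consist of the foliations that have a holonomy map $h:A(Y,k)\to T$ with $|h-\Phi^1_Y|<1/k$.

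\begin{pr}\label{flows}
The set $\U(T,Y,k)$ is open and dense in $\V(T)$.
\end{pr}

\begin{proof}
Openness follows from (H1). Let $\F\in\V(T)$, and let $K$ contain the paths that define $\chi$. Let $z_*\in\B_1$ be the fixed point of $\chi$, and let $L$ be the leaf through $z_*$. Choose an admissible $g$ with a zero on $L$, and a point $q\in L\cap\Omega_g$. We use a single pole $c_1=g(q)$, so that $H=\{g=c_1\}$.

Join $z_*$, in $L\setminus H$, to a point of the plaque through $q$. The holonomy along this path lets us use the coordinate $z$ of $T$ as the transversal coordinate near $q$. In these coordinates choose a $g$-box $\Delta\times W$ around $q$, with $W$ centered at $z_*$. By (S2), if the box is small, then all polynomial vector fields in $(t,z)$ are uniform limits on it of global vector fields.

Fix $m$ with $\chi^m(\overline\B_1)\subset W$. This set is polynomially convex. Indeed, $\chi(\B_2)$ is convex, hence a Runge domain, so $\chi$ sends polynomially convex compact subsets of $\B_2$ to polynomially convex sets. The field $(\chi^m)_*Y$ is holomorphic near $\chi^m(\overline\B_1)$, so it is a uniform limit there of polynomial fields. Thus there is a global field $w_1$ for which $Y_1(c_1,\cdot)$ is as close as we wish to $(\chi^m)_*Y$ on $\chi^m(\overline\B_1)$.

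Let $\Phi$ be the flow of $Y_1(c_1,\cdot)$. The trajectories of $(\chi^m)_*Y$ starting in $\chi^m(A(Y,k))$ stay in a compact subset of $\chi^m(\B_1)$ up to time $1$. So we can arrange that
$$
|\chi^{-m}\circ\Phi^1\circ\chi^m-\Phi^1_Y|<1/k\quad\text{on }A(Y,k).
$$
Now consider the following holonomy map of $\F_\eps$. Follow the paths of $\chi^m$, go to the box, make $\lfloor1/\eps\rfloor$ turns around $c_1$, come back to $T$, and follow the paths of $\chi^m$ backwards. By (H1) and Lemma \ref{flow} it tends to $\chi^{-m}\circ\Phi^1\circ\chi^m$. Hence $\F_\eps\in\U(T,Y,k)$ for small $\eps$.
\end{proof}

From now on $\alpha=\frac{i}{2\pi}\log4$, so that $e^{2\pi i\alpha}=1/4$.

\begin{lemma}\label{linear}
\begin{enumerate}
\item There is a countable family of embedded balls $T$ for which the union of the sets $\V(T)$ is dense.
\item For every compact set $K_0$, the foliations with a singular point outside $K_0$ contain an open dense set.
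\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{model} to $\xi=x\p_x+\alpha z\p_z$, where $(x,z)\in\C\times\C^{n-1}$, with $R=10$ and $K\supset K_0$. The holonomy of $\xi$ along $|x|=1$ is $z\mapsto z/4$. This gives the first statement, with $T=\iota(\{1\}\times\B_4)$.

For the second one, let $\G$ be close to the foliation of $\iota_*\xi$ on $\iota(\p\B_1)$, and suppose that $\G$ is regular on $\iota(\overline\B_1)$. Then it is tangent there to a nowhere vanishing continuous vector field. On the sphere this field is homotopic, through nonvanishing fields, to $\lambda\xi$ for some $\lambda:\p\B_1\to\C^*$. The map $\lambda$ is null-homotopic because $n\ge2$. This is impossible, since $\xi$ has index $1$.
\end{proof}

\section{Control of the conformal type.}\label{sec:conf}

\subsection{Forks and the energy estimate.}

\begin{df}
A \emph{fork} of a foliation consists of
\begin{itemize}
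\item an open set $V\Subset X\setminus\Sigma$ and a function $s$, holomorphic near $\overline V$, that has no critical points on the leaves;
\item a compact subset $A$ of a fiber $V\cap\{s=s_0\}$, with nonempty interior in the fiber;
\item two piecewise smooth loops $\ell_0,\ell_1$ in $\C$, based at $s_0$.
\end{itemize}
We require that, from each point of $A$, both loops lift to leafwise paths in $V$. The resulting holonomy maps $h_0,h_1$ must send $A$ to disjoint subsets of the interior of $A$.
\end{df}

For a given fork choose $\rho>0$ with the following property. For each point $x$ of each lifted path, the closed disc of radius $2\rho$ about $s(x)$ lifts to a leafwise disc in $V$ centered at $x$. Let $D(x)$ be the lift of the concentric open disc of radius $\rho$. Lifts are unique, so the discs centered at distinct points with the same value of $s$ are disjoint. For the same reason $h_0$ and $h_1$ are injective. The same data form a fork, with the same $\rho$, for all nearby foliations.

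Let $L$ be a leaf and let $y\in A\cap L$. Put $A_0=\{y\}$ and $A_{k+1}=h_0(A_k)\cup h_1(A_k)$. The set $A_k$ consists of exactly $2^k$ points. The \emph{tree} $\T(y)$ is the union of the discs $D(x)$, where $x$ runs over the lifts of $\ell_0$ and $\ell_1$ that start in $\bigcup_kA_k$. It is a connected subset of $L\cap V$. For a function $u$ on $L$, let $\bar u(x)$ be its mean over $D(x)$ with respect to the area in the coordinate $s$.

\begin{lemma}\label{energy}
Let $u\ge0$ be a smooth function on $L$ with finite Dirichlet integral $E$ over $L\cap V$. Suppose that $u(x)\to\lambda\in[0,\infty]$ as $x\in\T(y)$ leaves the compact subsets of $L$. Then $\lambda$ is finite and
$$
|\lambda-\bar u(y)|\le\kappa\sqrt E,\qquad \kappa=\frac{4\,l}{\rho\sqrt\pi},
$$
where $l$ is the larger of the lengths of $\ell_0$ and $\ell_1$.
\end{lemma}

\begin{proof}
Let $m_k$ be the average of $\bar u$ over $A_k$. Parametrize $\ell_j$ by arc length $\tau$, and let $x_\tau$ be its lift starting at $x\in A_k$. We compute gradients and areas in the coordinate $s$, which does not affect the Dirichlet integral. The Cauchy--Schwarz inequality gives
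$$
\Big|\frac d{d\tau}\bar u(x_\tau)\Big|\le\frac1{\rho\sqrt\pi}\Big(\int_{D(x_\tau)}|\nabla u|^2\Big)^{1/2}.
$$
For fixed $\tau$ the $2^k$ discs $D(x_\tau)$ are disjoint. So the sum of the right-hand sides over $x\in A_k$ is at most $2^{k/2}\sqrt E/(\rho\sqrt\pi)$. Integrating in $\tau$ and averaging over $j=0,1$, we obtain
$$
|m_{k+1}-m_k|\le2^{-k/2}\,\frac{l\sqrt E}{\rho\sqrt\pi}.
$$
Hence $m_k$ has a finite limit, which differs from $m_0=\bar u(y)$ by at most $\kappa\sqrt E$.

The discs $D(x)$, $x\in A\cap L$, lie in distinct plaques of one flow-box, and they fill a relatively compact part of it. A compact subset of $L$ therefore meets only finitely many of them. Since $A_k$ has $2^k$ points, it follows that $m_k\to\lambda$.
\end{proof}

\begin{corollary}\label{nopuncture}
Let $y\in A\cap L$.
\begin{enumerate}
\item The leaf $L$ is a hyperbolic Riemann surface.
\item Suppose that $L$ is a cylinder, $\gamma\subset L$ is an embedded essential loop, and $\T(y)$ lies on one side of $\gamma$. Then the end of $L$ on this side is not a puncture.
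\end{enumerate}
\end{corollary}

\begin{proof}
Near a puncture $\zeta=0$ the function $\log\log(1/|\zeta|)$ tends to infinity and has finite Dirichlet integral. Cut it off away from the puncture and apply Lemma \ref{energy}. This proves the second statement. The same argument shows that $L$ is neither $\C$ nor $\C^*$, because all ends of these surfaces are punctures. Finally, a Stein manifold contains no compact leaves.
\end{proof}

\subsection{Annuli with almost prescribed modulus.}

\begin{pr}\label{modulus}
Let $J\subset(0,\infty)$ be an open interval. There is an open dense set of foliations that have a fork and a non-simply connected leaf $L$ with the following property: if $L$ is a cylinder, then it is an annulus whose modulus belongs to $J$.
\end{pr}

\begin{proof}
Fix $\mu\in J$ and put $r=e^{\pi\mu}$. The ring $\mathcal R=\{1/r\le|x|\le r\}$ has modulus $\mu$. We build a model in which many trees grow from both boundary circles of this ring.

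\emph{Step 1: the model.} Fix a unit vector $\mathbf e\in\C^{n-1}$ and consider the affine equation
\begin{equation}\label{eq:one}
dz=\omega(s,z),\qquad \omega(s,z)=\alpha z\,\frac{ds}{s-2}+\mathbf e\,\frac{ds}{s-3}.
\end{equation}
For a large integer $M$ put $s_+=(x/r)^M$ and $s_-=(rx)^{-M}$. The model is
\begin{equation}\label{eq:full}
dz=\alpha z\,\frac{dx}x+\omega(s_+,z)+\omega(s_-,z).
\end{equation}
After clearing denominators it is given by a polynomial vector field $\xi$ on $\C^n$.

On $\mathcal R$ we have $|s_\pm|\le1$, so \eqref{eq:full} has no poles there. Its monodromy along $|x|=1$ is $z\mapsto z/4+b_M$. The last two terms of \eqref{eq:full} are exponentially small on this circle, so $b_M\to0$. Hence there is a single-valued solution over $\mathcal R$, and it tends to $0$ on $|x|=1$ as $M\to\infty$. Along each radius of $\mathcal R$ the total variation of $s_\pm$ is at most $1$. By Gronwall's inequality the solution is bounded on $\mathcal R$ by a constant $R_0$ independent of $M$.

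\emph{Step 2: the forks.} Put
$$
S=\{1/2<|s|<4,\ |\arg s|<\pi\},\qquad S_0=S\cap\{|s|<1\},\qquad s_0=3/4.
$$
Take simple loops in $S\setminus\{2,3\}$, based at $s_0$, one around $2$ and one around $3$. The solutions of \eqref{eq:one} are
$$
z=(s-2)^\alpha\Big(\mathrm{const}+\mathbf e\int\frac{(s-2)^{-\alpha}}{s-3}\,ds\Big).
$$
So the monodromy around $2$ is a dilation with ratio $1/4$ about some point $z_0$, and the monodromy around $3$ is the translation by a vector $b\ne0$.

Let $A$ be the closed ball with center $z_0$ and radius $R_1>\max(R_0+|z_0|,\,4|b|)$. Choose an integer $k$ with $R_1/2<k|b|<3R_1/4$. Let $\ell_0$ be the loop around $2$, and let $\ell_1$ be $\ell_0$ followed by $k$ turns around $3$. Their monodromies send $A$ to disjoint balls in the interior of $A$. Choose $\rho$ so that the closed $2\rho$-discs about the points of the loops lie in $S\setminus\{2,3\}$, and the one about $s_0$ lies in $S_0$. None of these data depends on $M$.

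For large $M$ the set $\{s_+\in S\}$ consists of $M$ disjoint \emph{outer} sectors in $\{|x|>1\}$, and $s=s_+$ is a coordinate on each of them. There $dx/x=ds/(Ms)$ and $s_-=r^{-2M}/s$. So in this coordinate \eqref{eq:full} tends to \eqref{eq:one} as $M\to\infty$. In the same way $s_-$ gives $M$ \emph{inner} sectors in $\{|x|<1\}$. Thus for large $M$ the model has a fork over each of the $2M$ sectors, always with the same $A,\ell_0,\ell_1,\rho$.

Fix such an $M$, to be specified below, and insert $\xi$ by Lemma \ref{model} with $R$ large. We obtain an open dense set of foliations that have, in some chart $\iota(\B_R)$,
\begin{itemize}
\item a leaf $L$ containing the graph $\Gamma$ of a holomorphic function over $\mathcal R$, such that the loop $\gamma=\Gamma\cap\{|x|=1\}$ is nondegenerate;
\item a fork over each of the $2M$ sectors, with the data above, such that the point $y_j$ of $\Gamma$ over $s_0$ in the $j$-th sector belongs to $A$.
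\end{itemize}

\emph{Step 3: the modulus.} The loop $\gamma$ is essential in $L$. Suppose that $L$ is a cylinder. The trees $\T(y_j)$ do not meet $\gamma$. The outer ones lie on one side of it and the inner ones on the other. By Corollary \ref{nopuncture}, $L$ is an annulus of finite modulus $\mu'$. Since it contains $\Gamma$, we have $\mu'\ge\mu$.

Let $u$ be the harmonic function on $L$ that tends to $0$ at the inner end and to $1$ at the outer end. Its Dirichlet integral is $E=1/\mu'\le1/\mu$. Let $E_j$ be its Dirichlet integral over the part of $L\cap\iota(\B_R)$ above the $j$-th sector. Then $\sum E_j\le E$. For an outer sector, Lemma \ref{energy} gives $|1-\bar u(y_j)|\le\kappa\sqrt{E_j}$.

In this sector consider the piece of $\Gamma$ over $S_0$. It contains $D(y_j)$, and in the coordinate $\log s$ it is a fixed rectangle. By the Poincar\'e inequality, the mean of $u$ over this piece, with respect to $d\log|x|\,d\arg x$, differs from $\bar u(y_j)$ by at most $\kappa'\sqrt{E_j}$. Here $\kappa'$ depends only on $\rho$.

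Up to measure zero, the $M$ outer pieces divide the part of $\Gamma$ over $2^{-1/M}r<|x|<r$ into parts of equal measure. So the mean of $u$ over this thin ring differs from $1$ by at most
$$
\frac{\kappa+\kappa'}M\sum_{j\ \mathrm{outer}}\sqrt{E_j}\le\frac{\kappa+\kappa'}{\sqrt{\mu M}}=:\eta_M.
$$
Hence the mean of $u$ over some circle $\Gamma\cap\{|x|=r_+\}$ is at least $1-\eta_M$. Likewise, its mean over some circle $\Gamma\cap\{|x|=r_-\}$, with $r_-<1<r_+$, is at most $\eta_M$. Integrate the radial derivative of $u$ between these circles and use the Cauchy--Schwarz inequality:
$$
1-2\eta_M\le\Big(\frac{E}{2\pi}\log\frac{r_+}{r_-}\Big)^{1/2}\le\sqrt{\mu/\mu'}.
$$
The constants $\kappa,\kappa'$ do not depend on $M$. So for $M$ large enough, depending only on $\mu$ and $J$, we get $\mu\le\mu'\le\mu(1-2\eta_M)^{-2}$ and $\mu'\in J$.
\end{proof}

\subsection{Removal of punctures at infinity.}

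A leaf might be a punctured disc whose puncture does not converge to a point of $X$. We show that this is exceptional.

Let $\W$ be an open set in the space of $C^1$ embeddings $S^1\to X$. Let $\N(\W)$ be the set of foliations that have a leaf $L$, biholomorphic to the punctured disc, and a nondegenerate loop $\gamma\in\W$ in $L$ such that
\begin{itemize}
\item the component $L_+$ of $L\setminus\gamma$ on the left of $\gamma$ is the one adjacent to the puncture, and it is not relatively compact in $X$;
\item every leafwise loop in $\W$ lies in $L$ and is homotopic to $\gamma$ there.
\end{itemize}

\begin{pr}\label{infinity}
The set $\N(\W)$ is nowhere dense.
\end{pr}

\begin{proof}
Let $\U(\W)$ be the set of foliations that have
\begin{enumerate}
\item a nondegenerate leafwise loop $\gamma'\in\W$;
\item a fork with $\overline V\cap\gamma'=\emptyset$;
\item a leafwise $C^1$ path that leaves $\gamma'$ transversally to the left, never meets it again, and ends at an interior point $y$ of $A$.
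\end{enumerate}
This set is open by (H1) and (H3). We show that $\N(\W)$ lies in its boundary, which is nowhere dense.

Suppose that a foliation belongs to both $\N(\W)$ and $\U(\W)$. Then $\gamma'$ is homotopic to $\gamma$ in $L$, so the puncture is on its left. The tree $\T(y)$ is on its left as well. This contradicts Corollary \ref{nopuncture}.

It remains to approximate $\F\in\N(\W)$ by elements of $\U(\W)$. Let $K\supset\gamma$. Since $L_+\not\subset K$, there are an admissible $g$ with a zero on $L_+$ and a point $q\in L_+\cap\Omega_g$. Take a small $g$-box $\Delta\times W$ centered at $q=(t_0,0)$. Choose a closed ball $A\subset W$ centered at $0$, distinct interior points $z_0,z_1$ of $A$, and distinct numbers $c_0,c_1\in\Delta\setminus\{t_0\}$.

For a fixed large $\theta$, the time-$\theta$ maps of the fields $z_0-z$ and $z_1-z$ send $A$ to disjoint subsets of its interior. By (S2) there are global fields $w_0,w_1$ whose transversal components are so close to these two fields that this remains true. Consider the family \eqref{eq:pert} with these two poles. By Lemma \ref{flow}, for small $\eps$ the foliation $\F_\eps$ has a fork inside the box, with $s=g$ and with the set $\{t_0\}\times A$. The closure of the box misses $K$.

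By (H2) there is a path that leaves $\gamma$ transversally and goes to $q$ inside $L_+\setminus H$. Both this path and $\gamma$ persist for $\F_\eps$. Hence $\F_\eps\in\U(\W)$ for small $\eps$.
\end{proof}

\section{Simultaneous elimination of exceptional sets.}\label{sec:sim}

\subsection{The residual set.}

If $\U$ is open and dense in an open set $\V$, then $\V\setminus\U$ is nowhere dense. We discard the following countably many nowhere dense sets:
\begin{enumerate}
\item[(a)] the sets $\V(P)\setminus\U(P,U)$, where $U$ and the interior of $P$ run over a countable base of $X$ consisting of relatively compact sets, and $P$ is the closure of its interior;
\item[(b)] the complement of $\bigcup_T\V(T)$ and the sets $\V(T)\setminus\U(T,Y,k)$, where $T$ runs over the family of Lemma \ref{linear}, $Y$ has coefficients in $\mathbb Q+i\mathbb Q$, and $k\ge2$;
\item[(c)] the complements of the sets in the second part of Lemma \ref{linear}, where $K_0$ runs over a compact exhaustion of $X$;
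\item[(d)] the complements of the sets in Proposition \ref{modulus}, where $J$ has rational endpoints;
\item[(e)] the sets $\N(\W)$, where $\W$ runs over a countable base of the space of $C^1$ embeddings.
\end{enumerate}
In the rest of this section $\F$ is a foliation that belongs to none of these sets.

Every regular point of $\F$ lies in some $P$ with $\F\in\V(P)$. So, by (a), \emph{every leaf of $\F$ is dense}. By (d), $\F$ has a fork, and then every leaf meets its set $A$. By Corollary \ref{nopuncture}, \emph{every leaf of $\F$ is hyperbolic}.

\subsection{Proofs of the main theorems.}

\begin{proof}[Proof of Theorem \ref{main2}]
By (b) there is a ball $T_0$ with $\F\in\U(T_0,Y,k)$ for all rational $Y$ and all $k$. Hence $\Phi^1_Y$ is a uniform limit of holonomy maps on every compact set whose trajectories stay in $\B_1\subset T_0$ up to time $1$.

All leaves are dense, so the leaves through $p$ and $p'$ meet $\B_1$. Composing $\phi$ with holonomy germs, we may assume that $T=T'=T_0$ and $p,p'\in\B_1$. We now decompose $\phi$ into flows, as is customary in Anders\'en--Lempert theory \cite{FR}.

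Deform $\phi$ to its affine part by rescaling, and use that $GL_{n-1}(\C)$ and $\B_1$ are connected. This gives a smooth path of germs $\phi_\theta$ at $p$, $0\le\theta\le1$, with $\phi_0=\mathrm{Id}$, $\phi_1=\phi$ and $\phi_\theta(p)\in\B_1$. On a small ball $W'$ centered at $p$ all the maps $\phi_\theta$ are injective and have convex images, contained in a compact subset of $\B_1$. Let $W\Subset W'$ be a smaller ball centered at $p$.

The isotopy is generated by the fields $Y_\theta=(\p_\theta\phi_\theta)\circ\phi_\theta^{-1}$. The domain $\phi_\theta(W')$ of $Y_\theta$ is convex, so $Y_\theta$ is a locally uniform limit there of polynomial fields with rational coefficients. Divide $[0,1]$ into short equal intervals. On each of them freeze $\theta$ and replace $Y_\theta$ by such a polynomial field. We find that $\phi$ is a uniform limit on $W$ of finite compositions of maps $\Phi^1_Y$, with $Y$ rational and all trajectories in a compact subset of $\B_1$. Each factor is a limit of holonomy maps near the compact set to which it is applied. Hence $\phi$ is a uniform limit of holonomy maps on $W$.
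\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
Suppose that a measurable union of leaves $S$ and its complement both have positive measure. Choose transversal sections $T,T'$, a density point $p$ of $S\cap T$ and a density point $p'$ of $T'\setminus S$. Let $\phi$ be the translation that takes $p$ to $p'$ in local coordinates. For a small ball $\beta$ centered at $p$, the set $S$ fills more than $2/3$ of $\beta$ and less than $1/3$ of $\phi(\beta)$. By Theorem \ref{main2} there are holonomy maps that converge to $\phi$, with their derivatives, near $\overline\beta$. They send $S\cap\beta$ into $S$, which is a contradiction.

For the second statement we may assume that $1$ is not an eigenvalue of $\Lambda$. Apply Theorem \ref{main2} to the linear germ $\Lambda$ at $p$. The approximating holonomy maps have fixed points that tend to $p$, and their derivatives at these points tend to $\Lambda$. The corresponding loops have nontrivial holonomy, so they are essential.
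\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We now assume in addition that $\F$ satisfies Theorem \ref{firsova}. We have seen that all leaves are dense and hyperbolic. A contractible hyperbolic surface is a disc, and a hyperbolic cylinder is a punctured disc or an annulus of finite modulus. This proves statements 1 and 2. Statement 4 follows from (d).

Let $L$ be a separatrix of a singular point $a$. There is a holomorphic map of the punctured disc to $L$ that tends to $a$ at the puncture. View $L$ as a bounded plane domain, by statement 2. The map extends holomorphically to the puncture. Its value there is not in $L$, because $a\notin L$. So this value is an isolated boundary point of $L$. Thus $L$ is a punctured disc, and $a$ is the limit in $X$ of its puncture. In particular $L$ determines $a$.

By (c) there are infinitely many singular points. They are complex hyperbolic, so each of them has a separatrix. Hence there are infinitely many separatrices.

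Conversely, let a leaf $L$ be a punctured disc. Take an embedded essential loop $\gamma\subset L$ that has the puncture on its left. It is nondegenerate by Theorem \ref{firsova}. By (H3) it has a basic neighborhood $\W$ in which every leafwise loop is homotopic to $\gamma$ in $L$. Since $\F\notin\N(\W)$, a neighborhood of the puncture is relatively compact in $X$. By (S1) and Riemann's theorem on removable singularities, the inclusion $L\to X$ extends holomorphically to the puncture. Denote its value there by $a$.

If $a$ were regular, the extended curve would lie, near the puncture, in the plaque through $a$. The puncture would then converge to $a$ in the topology of $L$, which is absurd. So $a$ is singular, and $L$ is a separatrix. This proves statement 3.
\end{proof}

\section{Appendix}

\subsection{Stein manifolds.}

A compact set $K\subset X$ is \emph{holomorphically convex} if for every $q\notin K$ there is $f\in\mathcal O(X)$ with $|f(q)|>\max_K|f|$. We use the following facts about such sets; see \cite{Ho}.

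\begin{enumerate}
\item[(S1)] $X$ embeds properly into some $\C^N$, and it is exhausted by holomorphically convex compact sets. Global sections span each fiber of a holomorphic vector bundle on $X$. By Sard's theorem, sections of $TX\otimes B$ with isolated zeros are dense.
\item[(S2)] (Oka--Weil.) A section of a holomorphic vector bundle that is holomorphic near $K$ is a uniform limit on $K$ of global sections. The set $K$ has arbitrarily small holomorphically convex compact neighborhoods. This applies in particular when $K$ is a point.
\item[(S3)] If $q\notin K$, there is $f\in\mathcal O(X)$ with $f(q)=1$ and $|f|<1/2$ on $K$. The set $K\cup\{q\}$ is holomorphically convex.
\item[(S4)] The set $X\setminus K$ is connected. Indeed, by the maximum principle it has no relatively compact components, and a connected Stein manifold of dimension at least $2$ has one end \cite{Se}.
\end{enumerate}

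\subsection{Complex foliations.}

For background see \cite{IY}. Leaves are taken in $X\setminus\Sigma$ and carry their own topology. A \emph{separatrix} is a leaf that contains a punctured germ of an analytic curve through a singular point. A singular point is \emph{complex hyperbolic} if it is nondegenerate and no two of its eigenvalues have real ratio. By the Briot--Bouquet theorem, such a point has a separatrix tangent to each eigendirection.

Let $T,T'$ be transversal sections and let $A\subset T$. Suppose that a continuous family of leafwise paths starts at the points of a neighborhood of $A$ and ends on $T'$. The map $A\to T'$ that sends the initial point of a path to its endpoint is a \emph{holonomy map}.

A \emph{complex cycle} is a nontrivial free homotopy class of loops on a leaf. It is \emph{hyperbolic} if its linear holonomy has no eigenvalues on the unit circle. We call an embedded leafwise $C^1$ loop \emph{nondegenerate} if $1$ is not an eigenvalue of its linear holonomy. Such a loop is essential in its leaf.

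\begin{enumerate}
\item[(H1)] A compact family of leafwise paths persists for all foliations that are close to the given one near these paths. The holonomy maps, with their derivatives, depend continuously on the foliation.
\item[(H2)] A hypersurface $H$ that does not contain a leaf meets it in a discrete subset of the leaf. So a leafwise path with endpoints outside $H$ can be moved off $H$ by a small deformation in the leaf.
\item[(H3)] A nondegenerate loop $\gamma$ persists for nearby foliations. For the foliation itself, every leafwise loop close to $\gamma$ lies in the leaf of $\gamma$ and is homotopic to $\gamma$ there. Both facts follow from the implicit function theorem applied to the holonomy map.
\end{enumerate}

\begin{lemma}\label{unbounded}
No leaf is relatively compact in $X$.
\end{lemma}

\begin{proof}
Embed $X$ in $\C^N$. Given a leaf $L$, choose $f\in\mathcal O(X)$ that vanishes on $\Sigma$ but not identically on $L$. If $\overline L$ is compact, then $|x|^2+\log|f|$ attains its maximum on $\overline L$ at a point where $f\ne0$. This point is regular, so the plaque through it lies in $\overline L$. The function is strictly subharmonic on the plaque, a contradiction.
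\end{proof}

\subsection{The topology on the space of foliations.}\label{app:top}

Fix a metric on the projectivized tangent bundle of $X$. A basic neighborhood of a foliation $\F$ is given by a compact set $C$ of regular points of $\F$ and a number $\delta>0$. It consists of the foliations that are regular on $C$ and whose tangent lines are $\delta$-close on $C$ to those of $\F$. This is the topology used in \cite{F}.

\begin{thebibliography}{99}

\bibitem{AD} A. Alvarez, B. Deroin, \emph{Structural stability of the Jouanolou foliation of degree 2}, arXiv:2303.09313.

\bibitem{Bel} M. Belliart, \emph{Sur certains pseudogroupes de biholomorphismes locaux de $(\C^n,0)$}, Bull. Soc. Math. France 129 (2001), 259--284.

\bibitem{CGM} A. Candel, X. G\'omez-Mont, \emph{Uniformization of the leaves of a rational vector field}, Ann. Inst. Fourier 45 (1995), 1123--1133.

\bibitem{DS} T.-C. Dinh, N. Sibony, \emph{Some open problems on holomorphic foliation theory}, arXiv:1807.05640.

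\bibitem{TF} T. Firsova, \emph{Topology of analytic foliations in $\C^2$. The Kupka--Smale property}, Proc. Steklov Inst. Math. 254 (2006), 152--168.

\bibitem{F} T. Firsova, \emph{Structure of leaves and the complex Kupka--Smale property}, Ann. Inst. Fourier 63 (2013), 1849--1879; arXiv:1105.2019.

\bibitem{FR} F. Forstneri\v c, J.-P. Rosay, \emph{Approximation of biholomorphic mappings by automorphisms of $\C^n$}, Invent. Math. 112 (1993), 323--349.

\bibitem{Geh} S. Gehlawat, \emph{Structural stability of the Jouanolou foliations in every degree}, arXiv:2609.35597.

\bibitem{G94} A. Glutsyuk, \emph{Hyperbolicity of phase curves of a general polynomial vector field in $\C^n$}, Funct. Anal. Appl. 28 (1994), no.~2.

\bibitem{GK} T. Golenishcheva-Kutuzova, \emph{A generic analytic foliation in $\C^2$ has infinitely many cylindrical leaves}, Proc. Steklov Inst. Math. 254 (2006), 180--183.

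\bibitem{GKK} T. Golenishcheva-Kutuzova, V. Kleptsyn, \emph{Minimality and ergodicity of a generic analytic foliation of $\C^2$}, Ergodic Theory Dynam. Systems 28 (2008), 1533--1544.

\bibitem{GoK} N. Goncharuk, Yu. Kudryashov, \emph{Cheap complex limit cycles}, arXiv:1702.00897.

\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{IY} Yu. Ilyashenko, S. Yakovenko, \emph{Lectures on Analytic Differential Equations}, Graduate Studies in Mathematics 86, Amer. Math. Soc., 2008.

\bibitem{LN94} A. Lins Neto, \emph{Simultaneous uniformization for the leaves of projective foliations by curves}, Bol. Soc. Brasil. Mat. 25 (1994), 181--206.

\bibitem{LR} F. Loray, J. C. Rebelo, \emph{Minimal, rigid foliations by curves on $\C P^n$}, J. Eur. Math. Soc. 5 (2003), 147--201.

\bibitem{LP} R. Lyons, Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

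\bibitem{Se} J.-P. Serre, \emph{Quelques probl\`emes globaux relatifs aux vari\'et\'es de Stein}, Colloque sur les fonctions de plusieurs variables, Bruxelles, 1953, 57--68.

\end{thebibliography}

\end{document}
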